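\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\LP{\mathcal{LP}}
\def\A{\mathcal{A}}
\def\ee{\varepsilon}
\def\Cox{\hfill\Box}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{titlepage}
\begin{center}
{\large\bf High derivatives of real-rooted functions have exactly\\
three kinds of local limit}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vfill
\noindent{\bf Abstract:}
We determine all local limits of high derivatives of real-rooted
polynomials and Laguerre--P\'olya functions. Nothing is assumed about
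the distribution of the zeros, and the function, location and scale may
vary with the order of the derivative. The limits are the cosines and two
explicit families of contour integrals, which include the Hermite,
Bessel, Airy and Pearcey functions. All of them arise from the
derivatives of a single function. As a consequence we find all
Laguerre--P\'olya functions with real-rooted primitives of every order.
\vfill
\end{titlepage}

\section{Introduction}

Differentiation has long been known to regularize real zeros. A theorem
attributed to M.~Riesz says that it cannot shrink the smallest gap.
Farmer and Rhoades~\cite{FR} and Berry~\cite{Berry} proposed that in the
long run it does much more: after rescaling, high derivatives should look
like a cosine. This was proved by Ki~\cite{Ki} for the Riemann
$\Xi$-function and by Gunns and Hughes~\cite{GH} for the Selberg class.
Pemantle and Subramanian~\cite{PS} proved it when the zeros form a Poisson
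process. Campbell, O'Rourke and Renfrew~\cite{COR} proved it for even
functions whose zero counting function varies regularly.

The cosine is not the only possible outcome. A polynomial differentiated
until few zeros remain typically becomes a Hermite
polynomial~\cite{HS,GK,COR}. Near the extreme zeros of a Hermite
polynomial one sees the Airy function. Each theorem of this kind starts
from a hypothesis on the zeros and identifies one limit. The question
behind them is which limits are possible at all. To our knowledge it has
been answered only when the remaining degree is fixed. In that case the
limits are the real-rooted Appell polynomials; see
Campbell~\cite{Campbell} and the related work~\cite{AN,Kostov}.

We answer the question in general. Theorem~\ref{th:main} lists every
local limit of high derivatives of Laguerre--P\'olya functions, and shows
that everything on the list occurs. In particular, if a limit has finite
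exponential type and its zeros have positive upper density, then the
zeros are perfectly spaced, whatever functions were differentiated.

Two classical classifications are close relatives. One of our families
resembles the generating functions in Edrei's theorem on doubly infinite
totally positive sequences~\cite{Edrei}. Another extends the densities
found by Newman~\cite{Newman} in classifying the even positive measures
whose Fourier transforms keep real zeros under every Gaussian weight.
Neither theorem is used here. As in~\cite{PS}, we work with Cauchy's
integral and its saddle point. The saddle is found by following a
characteristic of a complex Burgers equation. That equation governs the
global motion of zeros under differentiation~\cite{St,HK}, and estimates
along characteristics are familiar from random matrix theory~\cite{HL}.
The Fourier argument in Section~\ref{ss:flat} is adapted from Roe's
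characterization of the sine~\cite{Roe}. The main new ingredient is
Proposition~\ref{pr:saddle}. It locates the saddle from data at one point
of the $k^{th}$ derivative, with constants independent of $k$ and of the
function.

Section~\ref{sec:statements} states the results and reduces the main
theorem to three intermediate statements. Section~\ref{sec:saddle}
locates the saddle, and Section~\ref{sec:cauchy} passes to the limit in
the Cauchy integral. Section~\ref{sec:past} handles the remaining case,
which produces the cosine. Section~\ref{sec:converse} shows that every
limit occurs and proves the corollaries.

\section{Statements and preliminary results}\label{sec:statements}

\subsection{Formalities}

Write $D=d/dz$ and let $\HH$ be the upper half plane. Convergence of
analytic functions is locally uniform. A {\em real-rooted} polynomial is
a nonzero real polynomial with only real zeros. The Laguerre--P\'olya
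class $\LP$ consists of the nonzero limits of such polynomials.
Equivalently~\cite{Levin}, its members are the functions
$$f(z)=Az^me^{-\alpha z^2+\beta z}\prod_j(1-z/x_j)e^{z/x_j}$$
with real parameters, $A\ne0$, $\alpha\ge0$ and $\sum x_j^{-2}<\infty$.
For such an $f$, the modulus $|f(x+iy)|$ is nondecreasing in $|y|$. The
function $u=f'/f$ satisfies
\begin{equation}\label{eq:im}
-\Im u(z)=\Im z\,\Big(2\alpha+\sum_{f(x)=0}|z-x|^{-2}\Big).
\end{equation}
Applying $|1+s|\le e^{\Re s+|s|^2/2}$ to each factor gives, for
$\zeta\in\HH$,
\begin{equation}\label{eq:growth}
|f(z)|\le|f(\zeta)|\exp\Big(|u(\zeta)||z-\zeta|
 +\frac{|\Im u(\zeta)|}{2\Im\zeta}|z-\zeta|^2\Big).
\end{equation}
We often use the Schwarz--Pick inequality $|V'(z)|\le\Im V(z)/\Im z$ for
analytic maps $V:\HH\to\HH$.

The proof divides according to the size of
$$\Gamma_f(z):=(\Im z)^2\,|(f'/f)'(z)|,\qquad z\in\HH .$$
This is unchanged when $f$ is multiplied by an exponential. Let $K$ be the
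absolute constant of Proposition~\ref{pr:saddle}. Call $f\in\LP$
{\em flat} if $\Gamma_f\le K$ throughout $\HH$.

\begin{lem}\label{lem:flat}
If $f$ is flat, there is a number $w_0=b-ia$, with $a\ge0$, such that
$|f'/f(z)-w_0|\le K/\Im z$ on $\HH$. Moreover,
\begin{equation}\label{eq:twosided}
\Big|\log\Big|\frac{f(z)e^{-w_0z}}{f(i)e^{-iw_0}}\Big|\Big|
 \le3K\log(2+|z|)\qquad(\Im z\ge1),
\end{equation}
and, with $C$ depending only on $w_0$,
\begin{equation}\label{eq:PW}
|f(z)|\le C|f(i)|(2+|z|)^{3K}e^{b\Re z+a|\Im z|}\qquad(z\in\C).
\end{equation}
\end{lem}

\noindent{\sc Proof:} Let $u=f'/f$. Since $|u'(x+iy)|\le K/y^2$, the
value $u(x+iy)$ has a limit $w_0$ as $y\to\infty$. This limit is
independent of $x$ and is approached within $K/y$. For
\eqref{eq:twosided}, integrate $u-w_0$ from $i$ up to height $1+|z|$,
then across, then down to $z$. Conjugate symmetry and monotonicity in
$|\Im z|$ give~\eqref{eq:PW}. $\Cox$

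\subsection{The three families}

\begin{defn}\label{def:types}
All parameters below are real. A nonzero entire function $f$ is
\begin{itemize}
\item of {\bf type I} if $f(z)=Ae^{bz}\cos(az+c)$ or
$f(z)=e^{bz}(Az+A')$;
\item of {\bf type II} if, for some $\varphi,\psi\in\LP$ and $m\in\Z$,
\begin{equation}\label{eq:II}
f(z)=\frac{e^{bz}}{2\pi i}\oint_{|w|=1}
 e^{zw}\,w^m\varphi(w)\psi(1/w)\,dw ;
\end{equation}
\item of {\bf type III} if
\begin{equation}\label{eq:III}
f(z)=\frac1{2\pi i}\int_{\Re w=c}e^{zw}\,\Phi(w)\,dw ,
\end{equation}
where $|\Phi(c+i\tau)|=O(e^{-\kappa\tau^2})$ for some $\kappa>0$, and
\begin{equation}\label{eq:Phi}
\Phi(w)=Aw^me^{-\alpha w^4+\beta w^3+\gamma w^2+\delta w}
 \prod_j\Big(1-\frac w{\eta_j}\Big)
 e^{\frac w{\eta_j}+\frac{w^2}{2\eta_j^2}+\frac{w^3}{3\eta_j^3}}
\end{equation}
with $m$ a nonnegative integer, $\alpha\ge0$ and
$\sum\eta_j^{-4}<\infty$.
\end{itemize}
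\end{defn}

The limits found in~\cite{PS} are of type I. In type II, the choice
$\psi=1$ gives the Appell polynomials, which are the Hermite polynomials
when $\varphi=e^{-w^2/2}$. The choice $\varphi=1$, $\psi(s)=e^{-s}$,
$m=-1$ gives $J_0(2\sqrt z)$. In type III, $\Phi=e^{-w^3/3}$ with $c=-1$
gives the Airy function, and $\Phi=e^{-w^4+\gamma w^2}$ gives the real
Pearcey integrals.

\begin{pr}\label{pr:growth}
A function of type II is $e^{bz}$ times a function of exponential type
zero. A function of type III is not of exponential type.
\end{pr}

\noindent{\sc Proof:} The circle in~\eqref{eq:II} may be taken
arbitrarily small. In~\eqref{eq:III}, $e^{-cx}f(x)$ is bounded on $\R$.
If it had exponential type, the Paley--Wiener theorem would force
$\Phi(c+i\tau)$ to have compact support. This is impossible because
$\Phi$ is entire and nonzero. $\Cox$

\subsection{Main result and reduction to three statements}

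An entire function $f\not\equiv0$ is a {\em limit of high derivatives} if
\begin{equation}\label{eq:limit}
A_k\,e^{-B_kz}\,F_k^{(k)}(L_kz+X_k)\longrightarrow f(z)
\end{equation}
as $k\to\infty$ through some infinite set of integers. Here $F_k\in\LP$,
the numbers $A_k,B_k,L_k\neq0,X_k$ are real, and $B_k=o(\sqrt k)$.

The exponential factor, which also appears in~\cite{FR}, does not affect
the zeros. The bound on $B_k$ is needed because a stronger factor cancels
the smoothing. Indeed, if $F_k=e^{Bz}g$, then
\begin{equation}\label{eq:conj}
B^{-k}e^{k}e^{-Bz}F_k^{(k)}(z-k/B)=\big(e^{-D/B}(1+D/B)\big)^kg(z).
\end{equation}
When $B/\sqrt k\to\infty$, this recovers any real-rooted polynomial $g$
in the limit. Already for $B=\sqrt k$ and $g=2\cos^2z$, the limit is
$1+e^2\cos2z$, which belongs to none of the three families.

\begin{thm}[Main result]\label{th:main}
An entire function $f\not\equiv0$ is a limit of high derivatives if and
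only if it is of type I, II or III. Moreover, there is one function
$F\in\LP$ such that every function of these types arises
in~\eqref{eq:limit} with $F_k=F$ and $X_k=0$.
\end{thm}

Functions of exponential type zero have $o(r)$ zeros in $[-r,r]$. Thus
Proposition~\ref{pr:growth} gives the assertion about perfect spacing made
in the introduction. Three further consequences are proved in
Section~\ref{sec:converse}.

\begin{cor}\label{cor:prim}
A function $f\in\LP$ has a primitive of every order in $\LP$ if and only
if it is of type I, or of type II with $b=0$.
\end{cor}

\begin{cor}\label{cor:heat}
Let $f\not\equiv0$ be real entire of order less than two. Then
$e^{tD^2}f\in\LP$ for all $t>0$ if and only if $f$ is of type I or III.
\end{cor}

Corollary~\ref{cor:heat} describes the functions whose de Bruijn--Newman
constant is $-\infty$. It needs neither the evenness nor the positivity
assumed in~\cite{Newman}. The last corollary gives, for even functions,
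the exact condition that can replace the regular variation assumed
in~\cite{COR}.

\begin{cor}\label{cor:crit}
Let $F\in\LP$ be transcendental of order less than two, and put
$W(r)=\sum_{F(x)=0}r^2x^2/(r^4+x^4)$.
\begin{enumerate}[(i)]
\item If $W(r)\to\infty$ as $r\to\infty$, then every nonzero
subsequential limit of $A_kF^{(k)}(L_kz)$ is of type I.
\item If $F$ is even, then $F^{(2k)}(L_kz)/F^{(2k)}(0)\to\cos z$ for some
real sequence $L_k$ if and only if $W(r)\to\infty$.
\end{enumerate}
\end{cor}

We first put~\eqref{eq:limit} in a normal form, passing to subsequences
freely from now on. Absorb $A_k,L_k,X_k$ into $F_k$, and then approximate
$F_k$ by a real-rooted polynomial $p_k$. This gives
\begin{equation}\label{eq:normal}
e^{-B_kz}p_k^{(k)}(z)\longrightarrow f(z),\qquad B_k=o(\sqrt k).
\end{equation}
In particular $f\in\LP$. If $B_k\to b$, we may replace $f$ by $e^{bz}f$.
If $B_k\to-\infty$, we may replace $f(z)$ by $f(-z)$. These changes
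preserve the relevant types, so two cases remain:
$$\mbox{(A) }\ B_k=0\mbox{ for all }k;\qquad\qquad
 \mbox{(B) }\ B_k\to+\infty .$$

\begin{thm}[limits that are not flat]\label{th:curved}
Suppose~\eqref{eq:normal} holds and $f$ is not flat. In case (A), $f$ is
of type II with $b=0$. In case (B), $f$ is of type III.
\end{thm}

\begin{pr}[every limit has a past]\label{pr:past}
Suppose~\eqref{eq:normal} holds and $f$ is not of type I. Then there are
functions $f_t\in\LP$ with $f_0=f$, each a limit of the
form~\eqref{eq:normal} in the same case as $f$, such that:
\begin{itemize}
\item in case (A), $t=0,1,2,\ldots$ and $f_{t+1}'=f_t$;
\item in case (B), $t\in[0,\infty)$, $\partial_tf_t=f_t''$, and
$|f_t(z)|\le Ce^{C|z|^2}$ uniformly on each bounded time interval.
\end{itemize}
\end{pr}

For a flat function $f$, we write $e^{tD^2}f$ for its convolution with the
heat kernel. This converges by~\eqref{eq:PW}.

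\begin{thm}[a flat past forces a cosine]\label{th:flat}
Suppose that either $f_{t+1}'=f_t$ for $t=0,1,2,\ldots$, or
$f_t=e^{tD^2}f_0$ for $t\ge0$. If every $f_t$ is flat, then $f_0$ is of
type I.
\end{thm}

\noindent{\sc Proof of Theorem~\ref{th:main} from these statements:}
Assume~\eqref{eq:normal} and suppose that $f$ is not of type I. Let $f_t$
be given by Proposition~\ref{pr:past}.

\underline{Step 1: Case (A).} By Theorem~\ref{th:flat}, some $f_t$ is not
flat. By Theorem~\ref{th:curved}, it has the form~\eqref{eq:II} with
$b=0$. Differentiating $t$ times replaces $m$ by $m+t$. Hence $f$ is of
type II with $b=0$.

\underline{Step 2: Case (B).} Suppose $f$ is flat. Tychonoff's uniqueness
theorem for solutions of the heat equation bounded by $Ce^{Cx^2}$ gives
$f_t=e^{tD^2}f$. By~\eqref{eq:PW}, each $f_t$ is then of exponential type.
Theorem~\ref{th:curved} and Proposition~\ref{pr:growth} show that each
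$f_t$ is flat. Theorem~\ref{th:flat} now makes $f$ of type I, a
contradiction. So $f$ is not flat, and it is of type III by
Theorem~\ref{th:curved}.

\underline{Step 3: The converse.} This is proved, along with the existence
of $F$, in Section~\ref{ss:occur}. $\Cox$

\section{Locating the saddle point}\label{sec:saddle}

\subsection{Overview}

Let $p$ be real-rooted of degree greater than $k$. The function
$p(\zeta)(\zeta-z)^{-k}$ has a saddle where $\zeta=z+k\,p(\zeta)/p'(\zeta)$.
With no information on the zeros, this equation may be very unstable. We
therefore build an approximate solution by undoing one derivative at a
time.

For $0\le j\le k$ put $v_j=p^{(k-j)}/p^{(k-j+1)}$. By~\eqref{eq:im}, each
$v_j$ maps $\HH$ into $\HH$. The quotient rule gives
\begin{equation}\label{eq:rec}
v_{j+1}=v_j\,(1-v_{j+1}').
\end{equation}
Given $z_0\in\HH$, define a path in $\HH$ by
$$a_j=v_j(z_j),\qquad z_{j+1}=z_j+a_j .$$
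Along this path put
$$y_j=\Im z_j,\quad b_j=\Im a_j,\quad s_j=v_j'(z_j),\quad
 \lambda_j=\frac{s_jy_j}{b_j},\quad \ee_j=\frac{|a_j|}{y_j}.$$
The Schwarz--Pick inequality says that $|\lambda_j|\le1$. The errors made
in one step turn out to be proportional to $|1-\lambda_{j+1}|$. This extra
factor is what makes the final estimates uniform in $k$. All constants in
this section are absolute.

\subsection{One step}

\begin{lem}\label{lem:step}
There is $\ee_*>0$ such that if $\ee_j\le\ee_*$ and $d=|1-\lambda_{j+1}|$,
then
\begin{eqnarray}
|a_{j+1}-a_j|&\le&C\ee_j^2\,b_j\,d,\label{eq:stepa}\\
|s_{j+1}-s_j+s_js_{j+1}|&\le&C\ee_j^2\,b_j\,d/y_j.\label{eq:steps}
\end{eqnarray}
\end{lem}

\noindent{\sc Proof:} We first note a form of Schwarz's lemma. If
$\Psi:\HH\to\HH$ is analytic and fixes $i$, then
\begin{equation}\label{eq:schwarz}
|\Psi(\zeta)-\zeta|\le C|1-\Psi'(i)|\qquad(|\zeta-i|\le1/2).
\end{equation}
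To see this, transfer $\Psi$ to the unit disk, where it has the form
$w\chi(w)$ with $|\chi|\le1$ and $\chi(0)=\Psi'(i)$. Since $1-\chi$ has
nonnegative real part, $|1-\chi(w)|\le C|1-\chi(0)|$ for $|w|\le1/2$.

Drop the subscript $j$ and write $V=v_{j+1}$. By~\eqref{eq:rec},
\begin{equation}\label{eq:a}
a=V(z)+aV'(z).
\end{equation}
Thus $|V(z)-a|\le\ee\Im V(z)$, so $\Im V(z)\asymp b$. Harnack's inequality
gives $b_{j+1}\asymp b$, and clearly $y_{j+1}\asymp y$.
Apply~\eqref{eq:schwarz} to
$$\Psi(\zeta)=\frac{V(\Re z_{j+1}+y_{j+1}\zeta)-\Re a_{j+1}}{b_{j+1}} .$$
On the disk of radius $y_{j+1}/2$ about $z_{j+1}$, this shows that $V$
differs from an affine function by $O(bd)$. Cauchy's estimates give
$$|V''|\le Cbd/y^2,\qquad |V'''|\le Cbd/y^3
 \qquad\mbox{on the segment }[z,z+a].$$
Since $a_{j+1}=V(z+a)$, Taylor's theorem and~\eqref{eq:a}
prove~\eqref{eq:stepa}.

Differentiating~\eqref{eq:rec} at $z$ gives
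$$V'(z)+aV''(z)=s\,(1-V'(z)).$$
The left side is $s_{j+1}+O(\ee^2bd/y)$. On the right side,
$V'(z)=s_{j+1}+O(\ee bd/y)$ and $|s|\le b/y\le\ee$. This
proves~\eqref{eq:steps}. $\Cox$

\subsection{The whole path}

\begin{pr}[location of saddle]\label{pr:saddle}
There is an absolute constant $K$ such that, if
$\Gamma_{p^{(k)}}(z_0)\ge K$, then
$$|a_k-a_0|\le\frac{b_0}{10},\qquad
 |z_k-z_0-ka_k|\le\frac{y_0}{10},\qquad
 \Big|\frac1{s_k}-k\Big|\le\frac C{|s_0|}.$$
\end{pr}

\noindent{\sc Proof:} Write $\Gamma=\Gamma_{p^{(k)}}(z_0)$. Then
$$\Gamma=\frac{y_0^2|s_0|}{|a_0|^2}=\frac{|\lambda_0|\,y_0b_0}{|a_0|^2},
 \qquad\mbox{so}\qquad
 \ee_0\le\frac{|a_0|^2}{y_0b_0}=\frac{|\lambda_0|}\Gamma .$$
When $s_j\ne0$, define
$$q_j:=\frac1{s_j}-\frac{y_j}{b_j}=\frac{1-\lambda_j}{s_j}.$$
Note that $|q_0|\le2/|s_0|$. We show by induction, for $K$ large, that
\begin{equation}\label{eq:ind}
|a_i-a_0|\le b_0/10,\qquad s_i\ne0,\qquad|q_i|\le4/|s_0| .
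\end{equation}
Suppose this holds for $i\le j$. For these $i$ we have
$y_i\ge y_0+ib_0/2$ and $|a_i|\le2|a_0|$. Hence
$\ee_i\le2/\Gamma\le\ee_*$ and
\begin{equation}\label{eq:sum}
\sum_{i\le j}\ee_i^2\le4|a_0|^2\Big(\frac1{y_0^2}+\frac2{y_0b_0}\Big)
 \le\frac{C|\lambda_0|}\Gamma .
\end{equation}
Also $|\lambda_i|^{-1}=|1+q_ib_i/y_i|\le7/|\lambda_0|$. Therefore
\begin{equation}\label{eq:sum2}
\sum_{i\le j}\ee_i^2/|\lambda_i|\le C/\Gamma .
\end{equation}

Summing~\eqref{eq:stepa} with $d\le2$ gives
$|a_{j+1}-a_0|\le Cb_0/\Gamma$. The right side of~\eqref{eq:steps} equals
$C\ee_j^2d|s_j|/|\lambda_j|$, which is less than $|s_j|$. So
$s_{j+1}\neq0$. Divide~\eqref{eq:steps} by $s_js_{j+1}$ and use
$d/|s_{j+1}|=|q_{j+1}|$ to get
$$\Big|\frac1{s_{j+1}}-\frac1{s_j}-1\Big|
 \le\frac{C\ee_j^2}{|\lambda_j|}\,|q_{j+1}| .$$
Next, $y_{j+1}=y_j+b_j$ and $y_{j+1}/b_{j+1}\le1/|s_{j+1}|$.
So~\eqref{eq:stepa} gives
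$$\Big|\frac{y_{j+1}}{b_{j+1}}-\frac{y_j}{b_j}-1\Big|
 =\frac{y_{j+1}}{b_{j+1}}\cdot\frac{|b_{j+1}-b_j|}{b_j}
 \le C\ee_j^2\,|q_{j+1}| .$$
Subtracting, $|q_{j+1}-q_j|\le C\ee_j^2|q_{j+1}|/|\lambda_j|$. The same
holds at all earlier steps, so~\eqref{eq:sum2} yields
$|q_{j+1}|\le2|q_0|$. This completes the induction and proves the first
assertion.

We now have
$$|1-\lambda_j|=|s_jq_j|\le\frac{b_j}{y_j}\cdot\frac4{|s_0|}
 \le\frac{Cy_0}{|\lambda_0|\,y_j},\qquad j\le\frac{2y_j}{b_0}.$$
Insert these in~\eqref{eq:stepa}, sum by parts, and use~\eqref{eq:sum}:
$$|z_k-z_0-ka_k|=\Big|\sum_{j=1}^kj\,(a_j-a_{j-1})\Big|
 \le\frac{Cy_0}{|\lambda_0|}\sum_{j<k}\ee_j^2\le\frac{Cy_0}\Gamma .$$
This is the second assertion. Its imaginary part gives
$y_k/b_k=k+O(y_0/b_0)$. Since $1/s_k=q_k+y_k/b_k$ and
$y_0/b_0\le1/|s_0|$, the third follows. $\Cox$

\section{The Cauchy integral}\label{sec:cauchy}

This section proves Theorem~\ref{th:curved}. Fix $z_0$ with
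$\Gamma_f(z_0)>K$. Constants may now depend on $f$ and $z_0$, but not on
$k$. Write $B=B_k$ and $M=1+B$, so that $M^2=o(k)$. Put
$$g_k(w):=w^kp_k(k/w),\qquad h_k:=g_k'/g_k .$$
The function $g_k$ is a real Laurent polynomial with only real zeros.
Substituting $\zeta=k/w$ in Cauchy's formula gives, for $R|z|<k$,
\begin{equation}\label{eq:cauchy}
p_k^{(k)}(z)=\frac{k!}{k^k}\,\frac1{2\pi i}\oint_{|w|=R}
 g_k(w)\Big(1-\frac{zw}k\Big)^{-k-1}\frac{dw}w .
\end{equation}

\subsection{Compactness of the integrand}

\begin{lem}\label{lem:point}
Along a subsequence there are points $w_k$ with $w_k-B\to\omega$, where
$\Im\omega<0$, such that
\begin{equation}\label{eq:point}
h_k(w_k)=O(1),\qquad h_k'(w_k)=O(1),\qquad\Im h_k(w_k)\le-y_0/2 .
\end{equation}
\end{lem}

\noindent{\sc Proof:} For large $k$, Proposition~\ref{pr:saddle} applies
to $p_k$. Let $u_k$ be the logarithmic derivative of $e^{-Bz}p_k^{(k)}$,
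so that $v_0=1/(B+u_k)$. We have $u_k\to u=f'/f$ on $\HH$, with
$\Im u(z_0)<0$ and $u'(z_0)\ne0$. Therefore
$$|a_0|\asymp M^{-1},\qquad b_0\asymp M^{-2},\qquad|s_0|\asymp M^{-2}.$$
Since $1/k=o(b_0)$, the proposition gives $|z_k/k-a_0|\le b_0/5$ for large
$k$. Put $w_k=k/z_k$. Then
$$|w_k-B-u_k(z_0)|\le\frac{b_0}{4|a_0|^2}=\frac{|\Im u_k(z_0)|}4 ,$$
which provides $\omega$.

In terms of $\zeta=k/w$ we have $h_k(w)=\zeta-\zeta^2/(kv_k(\zeta))$. Put
$\theta=z_k/(ka_k)=1+O(M/k)$. Direct computation gives
$$h_k(w_k)=-\theta\,(z_k-ka_k),\qquad
 h_k'(w_k)=-\frac k{w_k^2}\Big[(1-\theta)^2+\theta^2(ks_k-1)\Big].$$
Here $z_k-ka_k$ is within $y_0/10$ of $z_0$. Also $1/s_k=k+O(M^2)$, so
$ks_k-1=O(M^2/k)$. As $|w_k|\asymp M$, this proves~\eqref{eq:point}.
$\Cox$

These bounds at one point control $h_k$ everywhere. Let $\eta$ run over
the zeros of $g_k(B+w)$ other than $-B$, with multiplicity, and put
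$\rho_\eta=(B+\eta)^2/M^2$. For some integer $n$,
$h_k(B+w)=n/(B+w)+\sum1/(w-\eta)$. Consequently
$$E_k(w):=\frac{(B+w)^2}{M^2}\,h_k(B+w)
 =\ell_k(w)+\sum_\eta\frac{\rho_\eta}{w-\eta},$$
where $\ell_k$ is a real affine function.

Let $\omega_k=w_k-B$. The third divided difference of $E_k$ at the nodes
$\omega_k,\omega_k,\overline{\omega_k},\overline{\omega_k}$ is bounded,
by~\eqref{eq:point} and conjugate symmetry. It annihilates $\ell_k$ and
equals $-\sum\rho_\eta|\omega_k-\eta|^{-4}$. Hence the positive measures
\begin{equation}\label{eq:mu}
\mu_k:=\sum_\eta\frac{\rho_\eta}{1+\eta^4}\,\delta_\eta
 \qquad\mbox{have bounded total mass.}
\end{equation}
The identity
$$\frac{1+\eta w^3}{w-\eta}
 =\frac{1+\eta^4}{w-\eta}+\eta^3+\eta^2w+\eta w^2$$
shows that
\begin{equation}\label{eq:rep}
E_k(w)=Q_k(w)+\int\frac{1+\eta w^3}{w-\eta}\,d\mu_k(\eta),
\end{equation}
where $Q_k$ is a real polynomial of degree at most two. The kernel extends
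continuously to $\eta=\infty$ with value $-w^3$. So $Q_k(\omega_k)$ and
$Q_k'(\omega_k)$ are bounded, and therefore so are the coefficients of
$Q_k$. Pass to a subsequence along which $Q_k\to Q$ and $\mu_k\to\mu$
weakly on $\R\cup\{\infty\}$. Then $E_k$ converges off the real line.

\subsection{Case (A): a closed contour}

Here $\rho_\eta=\eta^2$. By~\eqref{eq:mu}, the number of zeros of $g_k$ in
any compact subset of $\R\setminus\{0\}$ is bounded. Along a subsequence
we may fix $R$ such that the zeros stay away from $\pm R$.
By~\eqref{eq:rep}, $h_k$ is bounded on $|w|=R$. Write
$$g_k(w)=c_kw^{m_k}\varphi_k(w)\psi_k(1/w),$$
where
$$\varphi_k(w)=\prod_{|\eta|>R}(1-w/\eta),\qquad
 \psi_k(s)=\prod_{|\eta|<R}(1-\eta s).$$
On $|w|=R$, the Laurent coefficients of $h_k$ of index $-1$, $0$ and $-2$
are $m_k$, $-\sum_{|\eta|>R}\eta^{-1}$ and $\sum_{|\eta|<R}\eta$. These
are therefore bounded. By~\eqref{eq:mu}, so are $\sum_{|\eta|>R}\eta^{-2}$
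and $\sum_{|\eta|<R}\eta^2$. It follows that $|\varphi_k(s)|$ and
$|\psi_k(s)|$ are at most $e^{C(|s|+|s|^2)}$. Both functions equal $1$ at
the origin. Along a subsequence,
$$g_k(w)/c_k\longrightarrow g(w)=w^m\varphi(w)\psi(1/w),
 \qquad\varphi,\psi\in\LP .$$
By~\eqref{eq:cauchy}, real multiples of $p_k^{(k)}$ converge to
$$I(z)=\frac1{2\pi i}\oint g(w)e^{zw}\frac{dw}w .$$

Suppose $I\equiv0$. Then $g$ has no Laurent coefficients of index at most
zero, so it is entire. Thus $\psi$ is a polynomial and $g\in\LP$.
By~\eqref{eq:im}, $\Im(g'/g)\ge0$ in the lower half plane. But
\eqref{eq:point} gives $\Im(g'/g)(\omega)\le-y_0/2$. So $I\not\equiv0$,
and $f$ is a real multiple of $I$. It is of type II with $b=0$.

\subsection{Case (B): a vertical contour}

Now $\rho_\eta\to1$ uniformly for bounded $\eta$. So the zeros of
$g_k(B+w)$ converge, with multiplicity, to a locally finite real multiset
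$Z$ with $\sum_{\eta\in Z}(1+\eta^4)^{-1}<\infty$. By~\eqref{eq:rep},
$$h_k(B+w)\longrightarrow Q(w)-\mu(\{\infty\})w^3
 +\sum_{\eta\in Z}\frac{1+\eta w^3}{(1+\eta^4)(w-\eta)} .$$
For $\eta\ne0$, compare the summand with
$(w-\eta)^{-1}+\eta^{-1}+w\eta^{-2}+w^2\eta^{-3}$. The difference is a
quadratic in $w$ whose coefficients are $O(|\eta|^{-5})$ for large $\eta$.
The limit is therefore $\Phi'/\Phi$ for a function $\Phi$ of the
form~\eqref{eq:Phi}, with $4\alpha=\mu(\{\infty\})$.

This convergence is uniform on every circle $|w|=r$ that avoids $Z$.
Divide out the zeros inside such a circle and apply the maximum principle
to the logarithmic derivative of the quotient. We obtain real constants
$c_k$ such that
$$c_k\,g_k(B+w)\longrightarrow\Phi(w)\qquad\mbox{on }\C .$$

It remains to control the rest of the contour. In~\eqref{eq:cauchy} take
$R=B+c$, where $c=\Re\omega$, and write $w=Re^{i\tau/R}$ with
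$|\tau|\le\pi R$. For bounded $\tau$ we have $w-B\to c+i\tau$. Put
$X=|w-R|^2$, so that $X\ge4\tau^2/\pi^2$. For real $x$,
$$|w-x|^2=(R-x)^2+xX/R .$$
Hence $\log|c_kg_k(w)|$ is a concave function of $X$ on the circle.

By~\eqref{eq:point},
$$\frac d{d\tau}\log|\Phi(c+i\tau)|=-\Im\frac{\Phi'}\Phi(\omega)>0
 \qquad\mbox{at }\tau=\Im\omega<0 .$$
Since $|\Phi(c+i\tau)|$ is even in $\tau$, there are $0<\tau_1<\tau_2$
with $|\Phi(c+i\tau_2)|<|\Phi(c+i\tau_1)|$. For large $k$, the chord of
our concave function between the corresponding values of $X$ has slope
bounded above by a negative constant. Beyond $\tau_2$, the function lies
below the line extending this chord. For $|\tau|\le\tau_2$ it is bounded
above by locally uniform convergence. Thus, for some $\kappa>0$,
$$|c_kg_k(Re^{i\tau/R})|\le Ce^{-\kappa\tau^2}\qquad(|\tau|\le\pi R),$$
and $\Phi(c+i\tau)$ obeys the same bound.

Finally, $R^2=o(k)$. For bounded $z$, uniformly on the circle,
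$$e^{-Bz}(1-zw/k)^{-k-1}=(1+o(1))\,e^{z(w-B)},$$
and $|w-B|\le|\tau|+|c|$. Dominated convergence in~\eqref{eq:cauchy} shows
that real multiples of $e^{-Bz}p_k^{(k)}$ converge to
$\int\Phi(c+i\tau)e^{z(c+i\tau)}\,d\tau$. This is not identically zero, by
uniqueness of Fourier transforms. So $f$ is of type III, and
Theorem~\ref{th:curved} is proved. $\Cox$

\section{Flat limits}\label{sec:past}

\subsection{Constructing the past}

\noindent{\sc Proof of Proposition~\ref{pr:past}:}
Since $f$ is not of type I, it has at least two zeros or a Gaussian
factor. In particular $\deg p_k>k$ for large $k$. We use the notation of
Section~\ref{sec:saddle} with $p=p_k$.

\underline{Case (A).} By~\eqref{eq:im} we may fix $y$ with
$y|f'/f(iy)|>1$. Then $|v_0(iy)|/y$ stays below a constant less than one.
From~\eqref{eq:rec} and the Schwarz--Pick inequality,
$$|v_1(iy)|\le\frac{|v_0(iy)|}{1-|v_0(iy)|/y}=O(1).$$
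So $p_k^{(k-1)}(iy)=v_1(iy)p_k^{(k)}(iy)$ is bounded. Along a subsequence,
$p_k^{(k-1)}$ converges to a primitive $f_1\in\LP$ of $f$. A nonzero
derivative of a type I function is of type I, so $f_1$ is not of type I.
We may therefore repeat the argument to obtain $f_2,f_3,\ldots$

\underline{Case (B).} Put
$$G_j(z)=B^je^{-Bz-j}\,p_k^{(k-j)}(z+j/B),\qquad U_j=G_j'/G_j .$$
Then $G_0\to f$, and
\begin{equation}\label{eq:G}
G_{j-1}(z)=(G_j+G_j'/B)(z-1/B),\qquad v_j(z+j/B)=\frac1{B+U_j(z)}.
\end{equation}
Fix $T\geq 1$ and consider $j\le2TB^2$, noting that $B^2=o(k)$. Start the
path at $z_0=iY$, where $Y$ is a large constant. Then
$a_0=1/B+O(B^{-2})$, so $b_0=O(B^{-2})$.

As long as $|a_i-a_0|\le b_0/2$, we have $\ee_i\le3/(BY)$, and the sum of
the $\ee_i^2$ is at most $CT/Y^2$. If $Y$ is large in terms of $T$,
\eqref{eq:stepa} with $d\le2$ shows inductively that
$|a_j-a_0|\le b_0/2$ throughout the range. Hence $a_j=1/B+O(B^{-2})$. The
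points $z_j-j/B$ therefore stay in a compact subset of $\HH$, and
$U_j(z_j-j/B)=1/a_j-B$ is bounded.

Since $-U_j$ maps $\HH$ into $\HH$, Harnack's inequality bounds $U_j(i)$.
By~\eqref{eq:growth}, $|G_j(z)|\le C|G_j(i)|e^{C|z|^2}$. Taylor expansion
in~\eqref{eq:G} now gives, locally uniformly in $z$,
$$G_j-G_{j-1}=\frac{G_j''}{2B^2}+O\big(B^{-3}|G_j(i)|\big).$$
In particular $G_{j-1}(i)/G_j(i)=1+O(B^{-2})$. So $|G_j(i)|\asymp1$ for
$j\le2TB^2$. By the Arzel\`a--Ascoli theorem and a diagonal argument in
$T$, the functions $G_{\lfloor2tB^2\rfloor}$ converge along a subsequence
to a solution $f_t$ of $\partial_tf_t=f_t''$. Each $f_t$ is nonzero and
satisfies the stated growth bound. It is a limit of the
form~\eqref{eq:normal}, with derivatives of order $k-o(k)$. $\Cox$

\subsection{Proof of Theorem~\ref{th:flat}}\label{ss:flat}

Put $\mathsf m(w)=1/w$ in discrete time and $\mathsf m(w)=e^{w^2}$ in
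continuous time. Let $u_t=f_t'/f_t$.

\underline{Step 1: The number $w_0$ of Lemma~\ref{lem:flat} does not
depend on $t$.}
In discrete time, $u_{t-1}=u_t+u_t'/u_t$ and $|u_t'/u_t|\le1/\Im z$. In
continuous time, $\partial_tu_t=2u_tu_t'+u_t''$. At $z=iy$ this is
$O(y^{-2})$ as $y\to\infty$, locally uniformly in $t$. The claim follows
in both cases.

In discrete time we also have $w_0\ne0$. Otherwise~\eqref{eq:PW} would
make every $f_t$ a polynomial of degree at most $3K$, whereas each
primitive raises the degree.

\underline{Step 2: Growth in $t$.}
In discrete time, $f_t=f_0/(u_1\cdots u_t)$. In continuous time,
$\partial_t\log f_t=u_t^2+u_t'$. Evaluate at $iY$, where $Y=C(1+t)$, and
use $|u_t(iY)-w_0|\le K/Y$. In both cases
$$|f_t(iY)|\le C\,|\mathsf m(w_0)|^t\,|f_0(iY)| .$$
Write $w_0=b-ia$. By~\eqref{eq:twosided} and~\eqref{eq:PW}, the functions
$\phi_t(x)=e^{-bx}f_t(x)$ satisfy
\begin{equation}\label{eq:temp}
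|\phi_t(x)|\le C(2+t)^C(2+|x|)^C\,|\mathsf m(w_0)|^t\qquad(x\in\R).
\end{equation}

\underline{Step 3: The spectrum has at most two points.}
By~\eqref{eq:PW} and the Paley--Wiener--Schwartz theorem, the distribution
$\widehat{\phi_t}$ is supported in $[-a,a]$. Furthermore
$\widehat{\phi_0}=\mathsf m(b+i\xi)^{-t}\widehat{\phi_t}$, where
$1/\mathsf m$ is entire. For $|\xi|<a$ we have
$|1/\mathsf m(b+i\xi)|<|1/\mathsf m(w_0)|$. Let $\chi$ be a test function
supported in $(-a,a)$. Then~\eqref{eq:temp} gives
$$|\langle\widehat{\phi_0},\chi\rangle|
 =|\langle\widehat{\phi_t},\mathsf m(b+i\xi)^{-t}\chi\rangle|
 \le C(2+t)^Cr^t$$
for some $r<1$. Letting $t\to\infty$ shows that $\widehat{\phi_0}$ is
supported in $\{-a,a\}$. The same applies to every $\phi_t$. Therefore
$$f_t=P_te^{w_0z}+\overline{P_t}e^{\overline{w_0}z}\quad(a>0),
 \qquad\qquad f_t=P_te^{bz}\quad(a=0),$$
where $P_t$ is a polynomial and $\overline{P_t}$ has the conjugate
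coefficients. These polynomials evolve by
\begin{equation}\label{eq:Pt}
P_t=\mathsf m(w_0+D)^tP_0
 =\mathsf m(w_0)^t\exp\big(t\kappa_1D+t\kappa_2D^2+\cdots\big)P_0 .
\end{equation}
Here $(\kappa_1,\kappa_2)=(-1/w_0,\,1/(2w_0^2))$ in discrete time and
$(\kappa_1,\kappa_2)=(2w_0,1)$ in continuous time.

\underline{Step 4: The degree.} Let $n=\deg P_0$. Suppose first that
$a>0$. Then $-\kappa_1\in\HH$. By~\eqref{eq:Pt}, as $t\to\infty$,
$$t^{-n}\,\mathsf m(w_0)^{-t}e^{-w_0tz}f_t(tz)\longrightarrow
 c\,(z+\kappa_1)^n\qquad\mbox{on }\HH,$$
with $c\ne0$. The conjugate term disappears because it carries the factor
$e^{2iatz}$. The left side has no zeros in $\HH$, so Hurwitz's theorem
forces $n=0$.

Suppose next that $a=0$. Then $\kappa_2>0$ and each $P_t$ is real-rooted.
Comparing the top three coefficients in~\eqref{eq:Pt}, the sum of the
squared deviations of the zeros of $P_t$ from their mean is
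$S-2t\kappa_2n(n-1)$, with $S$ constant. This must stay nonnegative, so
$n\le1$. In both cases $f_0$ is of type I. $\Cox$

\section{The converse and the corollaries}\label{sec:converse}

\subsection{Every limit occurs}\label{ss:occur}

Let $\A_0$ be the set of nonzero functions $e^{bz}P(D)z^n$, with $b$ real,
$n\ge0$ and $P$ real-rooted. Let $\A$ be its closure. By the
Hermite--Poulain theorem, $P(D)$ preserves real-rootedness, so
$\A\subset\LP\cup\{0\}$. The set $\A$ is invariant under real dilations,
multiplication by $e^{bz}$, and the operators $P(D)$. It is also invariant
under real translations, because $e^{sD}=\lim(1+sD/l)^l$ on polynomials.

\begin{lem}\label{lem:closure}
Every function of type I, II or III lies in $\A$.
\end{lem}

\noindent{\sc Proof:} For type II, approximate $\varphi$ and $\psi$ by
real-rooted polynomials. Then $w^m\varphi(w)\psi(1/w)$ is replaced by
$P(w)w^{-n-1}$, and the integral by $P(D)z^n/n!$. In particular the
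Hermite polynomials lie in $\A$. So does their classical scaling limit
$\cos z$, and with it all of type I.

For type III, consider the functions $\Psi(w)=P(w)e^{tw^2+\delta w}$, with
$P$ real-rooted and $t,\delta$ real. They are closed under multiplication.
Their closure contains $e^{\beta w^3}$ and $e^{-\alpha w^4}$, as limits of
$$\big((1-w/\eta)e^{w/\eta+w^2/(2\eta^2)}\big)^n\qquad\mbox{and}\qquad
 \big((1-w^2/\eta^2)e^{w^2/\eta^2}\big)^n$$
with $n/\eta^3\to-3\beta$ and $n/\eta^4\to2\alpha$ respectively. Hence
$\Phi$ is a limit of such functions $\Psi_l$.

Each $\log|\Psi_l(c+i\tau)|$ is concave in $\tau^2$, and $\Phi(c+i\tau)$
decays. The chord argument of Section~\ref{sec:cauchy} therefore gives a
uniform Gaussian bound on $\Psi_l(c+i\tau)$ for large $l$. This forces
$t>0$, and it lets us pass to the limit in~\eqref{eq:III}. The integral
for $\Psi_l$ is a real multiple of $P(D)e^{-(z+\delta)^2/(4t)}$. This lies
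in $\A$, because $e^{-z^2/(4t)}=\lim(1+z/s)^ne^{-nz/s}$ with
$s=\sqrt{2tn}$. $\Cox$

We now construct the function $F$ of Theorem~\ref{th:main}. Choose a
sequence $e^{b_iz}H_i(z)$ in $\A_0$, with $H_i=P_i(D)z^{n_i}$, every tail
of which is dense in $\A_0$. We build $F$ as a product of real-rooted
polynomials, each equal to $1$ at the origin. Suppose the product $\Pi$ of
the first $i-1$ factors has degree $d$.

Put $q_l=P_i(D)z^{n_i+l}$, so that $q_l^{(l)}$ is a multiple of $H_i$. The
$r^{th}$ derivative of $(z^dq_l)^{(l+d)}$ at the origin equals
$q_l^{(l+r)}(0)\,(l+r+d)!/(l+r)!$. Hence suitable multiples of
$(z^dq_l)^{(l+d)}$ converge to $H_i$ as $l\to\infty$. Fix a large $l$ such
that $k_i:=l+d>\max(k_{i-1},ib_i^2)$. Let $q$ be a very small translate of
$q_l$ with $q(0)\ne0$.

As $L\to\infty$, a multiple of $\Pi(Lz)$ converges to $z^d$. So for large
$L_i$ there is a real $A_i$ with
$$\Big|A_ie^{b_iz}\,D^{k_i}\big[\Pi(L_iz)q(z)\big]-e^{b_iz}H_i(z)\Big|
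 <\frac1i\qquad(|z|\le i).$$
Take $q(z/L_i)/q(0)$ as the $i^{th}$ factor. If the $L_i$ grow fast
enough, the product converges to some $F\in\LP$, and later factors
preserve each of these strict inequalities. Since $b_i^2/k_i\to0$, every
nonzero element of $\A$ is a limit~\eqref{eq:limit} with $F_k=F$ and
$X_k=0$. With Lemma~\ref{lem:closure}, this completes the proof of
Theorem~\ref{th:main}. $\Cox$

\subsection{Proofs of the corollaries}

\noindent{\sc Proof of Corollary~\ref{cor:prim}:} If $f=F_k^{(k)}$ with
$F_k\in\LP$ for every $k$, we are in case (A). Step~1 of the proof of
Theorem~\ref{th:main} gives the stated forms. Conversely, lowering $m$ by
one in~\eqref{eq:II} with $b=0$ gives a primitive of the same form. A
function of type I has a primitive of type I unless it is a polynomial, in
which case it is of type II with $b=0$. All these functions lie in $\LP$
by Lemma~\ref{lem:closure}. $\Cox$

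\medskip
\noindent{\sc Proof of Corollary~\ref{cor:heat}:} We use two standard
consequences of Cauchy's estimates for functions $g$ of order less than
two. First, the power series $e^{tD^2}$, $t\in\R$, act on these functions
as a group, and agree with heat convolution for $t>0$. Second,
$\chi_l(D)g\to\chi(D)g$ whenever $\chi_l\to\chi$ and
$|\chi_l(w)|\le e^{C|w|^2}$.

Suppose $g=e^{tD^2}f\in\LP$. With $k=\lfloor2tB^2\rfloor$ and
$B\to\infty$, the right side of~\eqref{eq:conj} tends to $e^{-tD^2}g=f$.
Letting $t\to\infty$ along a diagonal exhibits $f$ as a limit in case (B).
By Step~2 of the proof of Theorem~\ref{th:main}, it is of type I or III.
Conversely, heat convolution preserves type I. It also preserves type III,
since it multiplies $\Phi$ by $e^{tw^2}$. $\Cox$

\medskip
\noindent{\sc Proof of Corollary~\ref{cor:crit}:}
For $(i)$, put $r_k=k|L_k|$. In~\eqref{eq:normal}, take $p_k$ to be a
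multiple of a long partial Hadamard product of $F(L_kz)$, with its
exponential factor replaced by a real-rooted polynomial. We may arrange
that the zeros retained account for half of $W(r_k)$. We may also arrange
that the logarithmic derivatives of $p_k$ and $F(L_kz)$ differ by at most
$k^{-2}$ on $\{|z|\le k^2,\ |\Im z|\ge1\}$.

Suppose the limit is not of type I. Then $p_k^{(k-j)}$ has a limit that is
not flat, for some fixed $j$. Section~\ref{sec:cauchy} applies with $k-j$
in place of $k$, a change that alters $W(r_k)$ by a bounded factor. The
bound~\eqref{eq:mu} says that $W(r_k)$ is bounded. So $r_k$ is bounded.
But $\zeta F'(\zeta)/F(\zeta)$ is bounded on bounded parts of any closed
sector in $\C$ that meets $\R$ only at the origin. This gives
$h_{k-j}(w_{k-j})=k/w_{k-j}+O(1)$, contradicting~\eqref{eq:point}.

For $(ii)$, note that the even Taylor coefficients of $F$ eventually
alternate strictly in sign. Suppose $W\to\infty$, and choose
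$L_k^2=-F^{(2k)}(0)/F^{(2k+2)}(0)$. The normalized derivatives are even
members of $\LP$ of the form $1-z^2/2+\cdots$, so they are bounded by
$e^{|z|^2/2}$. By $(i)$, each subsequential limit is of type I, and hence
equals $\cos z$.

Conversely, suppose $W(r_i)$ is bounded for some $r_i\to\infty$. Let $n_i$
be the number of zeros of $F$ in $[-r_i,r_i]$, which is even and tends to
infinity. With $x$ running over the positive zeros of $F$, the function
$w^{n_i}F(r_i/w)$ is a multiple of
$$\prod_{x\le r_i}\Big(1-\frac{x^2w^2}{r_i^2}\Big)
 \prod_{x>r_i}\Big(1-\frac{r_i^2}{x^2w^2}\Big).$$
Along a subsequence this converges to a function $\varphi(w)\psi(1/w)$.
Its constant Laurent coefficient is at least $1$, because all
contributions to it are nonnegative. Apply~\eqref{eq:cauchy} to
$F(r_iz/k)$ with $k=n_i-2$. The resulting limit of $k^{th}$ derivatives
has exponential type zero and a nonzero coefficient of $z^2$.

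On the other hand, suppose the even derivatives converged to $\cos z$ on
some sequence of scales. Then any nonzero limit on other scales would be a
multiple of $\cos az$ for some $a\ge0$. Indeed, an unbounded ratio of
scales would make zeros accumulate at the origin, which Hurwitz's theorem
forbids. The limit just constructed is not of this form. $\Cox$

\end{document}
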